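# The Sample Complexity of Randomly Initialized Gradient Descent for Phase Retrieval

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many Gaussian measurements gradient descent (GD) needs to solve real phase retrieval in $\mathbb R^p$ when it runs on the unmodified quartic loss, with a constant step size, from a random starting point. We prove that the answer is of order $p\log p$. With $Cp\log p$ measurements, GD reaches accuracy $\varepsilon$ in $O(\log(p/\varepsilon))$ iterations. The best previous guarantee of this kind that we know of requires order $p\log^{13}p$ measurements. With a small multiple of $p\log p$ measurements, GD fails. At the optimal sample size, the usual norm bounds on leave-one-out trajectories break down. We instead express the effect of each sample on its own prediction through a memory kernel, and prove that this kernel has small total mass.

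## 1 Introduction

Phase retrieval asks for a vector $\beta_*\in\mathbb R^p$ given $n$ measurements $y_i=(x_i^\top\beta_*)^2$. It is a standard test case for nonconvex learning. The simplest algorithm runs GD on the squared error from a random starting point. Chen, Chi, Fan and Ma (2019) proved that this works, with a constant step size and logarithmically many iterations, once $n\gtrsim p\log^{13}n$. They left the true sample size open. This raises the following question:

> *How many measurements does gradient descent need when it is given neither a good starting point nor a modified loss?*

The main difficulty is stability. The loss is quartic, so a constant step is safe only while no prediction $x_i^\top\beta_t$ is large. The standard way to verify this is to compare GD, in Euclidean norm, with a run that omits sample $i$.

From a random start, however, GD spends order $\log p$ iterations near the saddle points orthogonal to $\beta_*$. There the Hessian fluctuates by at least order $\sqrt{p/n}$, so a norm comparison loses a factor $\exp(c\sqrt{p/n}\log p)$. When $n\asymp p\log p$, this exceeds every power of $\log p$.

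Our approach comes from the study of cross-validation by Patil, Wu and Tibshirani (2024). For least squares, they showed that a sample influences its own GD prediction through a separate correction at every earlier iteration. This gives a recursion whose coefficients are quadratic forms in the omitted sample. They also used Talagrand's $T_2$-inequality to concentrate statistics of the whole path. We carry both ideas over to the quartic loss. The coefficients then concentrate around a deterministic kernel, which we can bound without bounding the norm of any perturbation sharply.

### 1.1 Summary of main results

1. **Failure below $p\log p$.** For any fixed step size $\eta$, GD does not converge to $\pm\beta_*$ when $p\le n\le\eta p\log p$ (Theorem 1). The proof is elementary.

2. **Success at $p\log p$.** For any fixed $\eta\le1/100$, GD converges linearly after $O(\log p)$ iterations once $n\ge C_0p\log p$ (Theorem 2). This determines the sample complexity up to a constant factor.

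3. **A bound on the memory of GD.** Until GD leaves the saddle points, the memory kernel is positive. Positivity and boundedness of the iterates force its mass to be $O(\sqrt{p\log p/n})$ (Proposition 8).

### 1.2 Related work

With spectral initialization, order $p\log p$ measurements suffice for step sizes of order $1/p$ (Candès et al., 2015) and $1/\log p$ (Ma et al., 2020). The closest result to ours is that of Chen et al. (2019). Han (2025) extends it to non-Gaussian designs at large aspect ratios, where GD follows a population recursion.

The loss has no spurious local minima when $n\gtrsim p\log^3p$ (Sun et al., 2018), and even when $n\gtrsim p\log p$ (Cai et al., 2023). These results give neither a constant step size nor a logarithmic iteration count. Order $p$ measurements suffice for truncated methods (Chen and Candès, 2017; Kovačević et al., 2026). Liu et al. (2024) study how large measurements distort the landscape near $\beta_*$ when $n=o(p\log p)$. The same measurements drive Theorem 1.

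Our kernel equations are a finite-sample form of dynamical mean-field theory, which is rigorous over fixed time horizons (Celentano et al., 2021; Dandi et al., 2026). Sarao Mannelli et al. (2020) study the dynamics of phase retrieval by methods from physics. Positivity of response and correlation functions is familiar for spherical spin glasses (Guionnet and Mazza, 2005; Ben Arous et al., 2006). Here it must be proved along with a horizon that grows with $p$.

Our analysis of the signal coordinate borrows the sign symmetry used by Chen et al. (2019) and the two-point argument of Jin et al. (2017).

## 2 Preliminaries

### 2.1 Gradient descent

Let $x_1,\dots,x_n$ be i.i.d. $N(0,I_p)$ and let $\|\beta_*\|=1$. Starting from an independent $\beta_0\sim N(0,I_p/p)$, GD iterates

$$
\beta_{t+1}=\beta_t-\eta\nabla f(\beta_t),\qquad f(\beta)=\frac1{4n}\sum_{i=1}^n\big((x_i^\top\beta)^2-y_i\big)^2. \tag{1}
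$$

By rotation invariance, take $\beta_*=e_1$. Write $x_i=(b_i,u_i)$ and $\beta=(\alpha,w)$, with $u_i,w\in\mathbb R^d$ and $d=p-1$. Let $U$ have rows $u_i^\top$, and put $\kappa=d/n$.

### 2.2 Driven and leave-one-out trajectories

For a level $\tau$ chosen later, let $\phi$ be the odd function with $\phi'(z)=3\min(z^2,\tau^2)$, and let $g_b(z)=\phi(z)-b^2z$. The truncated loss $\tilde f$ has gradient $n^{-1}\sum_i g_{b_i}(x_i^\top\beta)x_i$. This equals $\nabla f(\beta)$ when $\max_i|x_i^\top\beta|\le\tau$.

Given an *input* sequence $(\alpha_t)$, the *driven trajectory* is

$$
w_{t+1}=w_t-\frac\eta n\sum_i u_i\,g_{b_i}(z_{i,t}),\qquad z_{i,t}=\alpha_tb_i+u_i^\top w_t. \tag{2}
$$

If the input is the first coordinate of GD on $\tilde f$, then (2) gives the remaining coordinates. Set $g_{i,t}=g_{b_i}(z_{i,t})$, $h_{i,t}=g'_{b_i}(z_{i,t})$, and

$$
H_t=\frac1n\sum_i h_{i,t}u_iu_i^\top,\qquad J_{t,s}=(I-\eta H_{t-1})\cdots(I-\eta H_s),\qquad J_{s,s}=I.
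$$

A superscript $-i$ means that sample $i$ is omitted, while the input, $w_0$ and the factor $1/n$ are kept. The leave-one-out prediction is $\zeta_{i,t}=\alpha_tb_i+\omega_{i,t}$, where $\omega_{i,t}=u_i^\top w_t^{-i}$.

## 3 Failure below $p\log p$

**Theorem 1 (Necessary sample size).** *Fix $\eta>0$ and suppose $p\le n\le\eta p\log p$. The probability that (1) converges to $\beta_*$ or $-\beta_*$ tends to zero as $p\to\infty$.*

In this range, the largest measurement alone makes the solution unstable.

## 4 Success at $p\log p$

**Theorem 2 (Sufficient sample size).** *For each $\eta\in(0,1/100]$ there is a constant $C_0$ with the following property. If $C_0p\log p\le n\le p\log^{14}p$, then with probability at least $1-C_0/p$,*

$$
\min_\pm\|\beta_t\mp\beta_*\|\le(1-\eta)^{\,t-3\eta^{-1}\log p}\qquad\text{for all }t\ge3\eta^{-1}\log p.
$$

The upper limit on $n$ only simplifies the bookkeeping. Larger samples fall in the range treated by Chen et al. (2019).

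The proof rests on the leave-one-out recursion

$$
z_{i,t}\approx\zeta_{i,t}-\eta\kappa\sum_{r<t}R(t,r+1)\,g_{i,r},
$$

where $R(t,s)$ is the mean of $\operatorname{tr}J_{t,s}/d$. We show that $\|w_t\|^2$ is approximately a quadratic form in $R(t,\cdot)$. Near the saddle points, both $R$ and the coefficients of this form are nonnegative. No cancellation is then possible, so the bound $\|w_t\|=O(1)$ controls $R$.

## 5 Discussion

For a fixed small step size, Theorems 1 and 2 identify $p\log p$ as the order of the sample complexity. They do not identify the constant. Theorem 1 also does not address step sizes that vanish with $p$, so the threshold for gradient flow is not determined here.

The positivity argument uses the specific loss through two moment inequalities, given in (S.15) below. It may therefore apply to other problems in which GD spends a long time near saddle points.

---

# Supplement

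**Organization.** Section S.1 proves Theorem 1. Section S.2 sketches the proof of Theorem 2, which occupies Sections S.3–S.6.

**Notation and conventions.** Put

$$
L=\log p,\qquad T=\lceil4L/\eta\rceil,\qquad \sigma=\sqrt{\kappa T},\qquad \tau^2=\nu/\kappa.
$$

Parameters are chosen in this order: a small absolute constant $a$; an integer $t_2=t_2(a,\eta)$; a small $\epsilon\le a^2$; a small $\nu\le a/3$; and a large $C_0$. Since $\sigma^2\le5/(\eta C_0)$, the last choice makes $\sigma$ as small as needed. We then take $p$ large. Note that $\sigma\ge\kappa\ge L^{-15}$.

The constants $C,c$ are absolute, and $C'$ depends only on $(a,\eta)$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le p^{Ca}Y$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $\exp(-cp^a)$. Standard concentration inequalities are used as in Vershynin (2018).

## S.1 Proof of Theorem 1

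We have $\nabla^2f(\pm e_1)=2n^{-1}\sum_i b_i^2x_ix_i^\top$. Let $i$ maximize $b_i^2$. With probability tending to one, $b_i^2\ge1.5L$ and $\|u_i\|^2\ge0.9p$. Then $\eta\lambda_{\max}(\nabla^2f(e_1))\ge2.7$.

Thus the derivative of $\Phi(\beta)=\beta-\eta\nabla f(\beta)$ at $\pm e_1$ has an eigenvalue of modulus greater than one. This derivative is almost surely invertible, since its determinant is a nonzero polynomial in the data.

By the center-stable manifold theorem (Shub, 1987, Theorem III.7), the points whose forward orbits stay in a small neighborhood of such a fixed point lie in a $C^1$ disc of positive codimension. They form a Lebesgue null set. Since $\det D\Phi$ is a nonzero polynomial in $\beta$, preimages of null sets under $\Phi$ are null. Hence the set of starting points that converge to $\pm e_1$ is null. ∎

## S.2 Proof sketch for Theorem 2

**Step 1: Truncated GD converges.** Its Hessian is uniformly close to the population Hessian. This gives convergence and places its first coordinate in a deterministic class of inputs (Lemmas 1–3).

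**Step 2: Leave-one-out equations.** For each such input, every prediction follows the same scalar recursion, driven by its leave-one-out prediction (Lemmas 4–6).

**Step 3: The memory is small.** An induction establishes positivity and bounds the kernel (Lemma 7 and Proposition 8).

**Step 4: Truncation is never used.** The cubic force in the scalar recursion dominates the memory and keeps all predictions below $\tau$.

## S.3 Supporting lemmas

### S.3.1 Uniform control of the Hessian

The population loss $F=\mathbb Ef$ satisfies

$$
\nabla F=(3\|\beta\|^2-1)\beta-2\alpha e_1,\qquad \nabla^2F=(3\|\beta\|^2-1)I+6\beta\beta^\top-2e_1e_1^\top. \tag{S.1}
$$

Let $\mathcal E$ be the event that $\|U\|_{\rm op}\le2\sqrt n$, $\max_i\|u_i\|^2\le2d$, and

$$
\sup_{\|\beta\|\le2}\|\nabla^2\tilde f(\beta)-\nabla^2F(\beta)\|_{\rm op}\le\epsilon
$$

for the full sample and for every leave-one-out sample. Integrating from the origin shows that the gradients then differ by at most $2\epsilon$.

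Call $(b_i)$ *regular* if $\mathcal E$ holds w.o.p. conditionally on $(b_i)$, and

$$
\max_i b_i^2\le8L,\qquad \frac1n\sum_i e^{b_i^2/10}\le2,\qquad \Big|\frac1n\sum_i b_i^k-\mathbb Eb_1^k\Big|\le p^{-1/5}\quad(k\le6). \tag{S.2}
$$

**Lemma 1.** *The vector $(b_i)$ is regular with probability at least $1-C/p$.*

*Proof.* Gaussian tails and Markov's inequality give (S.2). The norm bounds on $U$ and its rows are standard. Deleting a sample changes the Hessian by at most $C(\nu+\kappa L)$, so it suffices to treat the full sample.

First consider $n^{-1}\sum_i b_i^2x_ix_i^\top$, given (S.2). Bernstein's inequality and a net show that its lower $d\times d$ block is within $\epsilon/10$ of $I$, except with probability $\exp(Cp-cn\epsilon^2/L)$. Its off-diagonal block is Gaussian with norm $O(\sqrt\kappa)$ w.o.p. Its corner is $3+o(1)$.

For the term involving $\phi'$, write $z_i=x_i^\top\beta$ and $\xi_i=x_i^\top v$, where $\|v\|=1$. For a constant $K$,

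$$
0\le\min(z^2,\tau^2)\xi^2-\min(z^2,K)\min(\xi^2,K)\le K\xi^2\mathbf 1_{\{\xi^2>K\}}+\xi^2\int_K^{\tau^2}\mathbf 1_{\{z^2>s\}}\,ds.
$$

The function $\min(z^2,K)\min(\xi^2,K)$ is bounded and Lipschitz. Its sample average therefore concentrates uniformly in $(\beta,v)$, by Hoeffding's inequality and a net. Its mean is within $Ce^{-cK}$ of $\mathbb Ez^2\xi^2$.

By a union bound, with probability $1-Ce^{-p}$ every submatrix $X_S$ of rows of the design satisfies

$$
\|X_S\|_{\rm op}^2\le C\{p+|S|\log(en/|S|)\}.
$$

Applied to $S=\{i:z_i^2>s\}$, this gives $|S|/n\le C\kappa/s+Ce^{-cs}$. Applying it once more gives

$$
\frac1n\sum_{i\in S}\xi_i^2\le C\big(\kappa+\sqrt{\kappa/s}+e^{-cs}\big).
$$

The same holds for $S=\{i:\xi_i^2>s\}$. The average remainder is thus at most $C(\sqrt\nu+K\sqrt\kappa+Ke^{-cK})$. Choose $K$ large and $\nu$ small.

This argument fails with unconditional probability at most $e^{-cp}$. Markov's inequality converts it into the required conditional statement. ∎

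### S.3.2 Stability of driven trajectories

For $t_1<T$, let $\mathcal B(t_1)$ be the box of inputs $(\alpha_t)_{t\le T}$ defined by the following constraints.

| Phase | Times | Constraint |
|---|---|---|
| I | $t\le t_1$ | $\lvert\alpha_t\rvert\le a(1+\eta)^{t-t_1}+p^{-1/4}$ |
| II | $t_1<t\le t_1+t_2$ | $\lvert\alpha_t\rvert\le1.2$ |
| III | $t>t_1+t_2$ | $0.9\le\alpha_t\le1.1$ |

An input in this box is *admissible* if, for some $t_0\le t_1$, we have $|\alpha_t|\le p^{-1/4}$ for $t<t_0$ and $0\le\alpha_{t_0}\le\dots\le\alpha_{t_1}$.

From now on assume $0.9\le\|w_0\|\le1.1$, which holds w.o.p. Put $m_t=3\alpha_t^2+3\|w_t\|^2-1$.

**Lemma 2.** *On $\mathcal E$, the following hold for the full and the leave-one-out trajectories.*

*(a) If all $|\alpha_r|\le1.2$, then $\|w_t\|\le1.1$. If $|\alpha_r|\le2a$ for $r\le t$, then*

$$
-Ca^2\le m_t\le C(1-\eta)^t+Ca^2. \tag{S.3}
$$

*(b) Let the input lie in a box. Let $H$ be an average of the $ww$-blocks of $\nabla^2\tilde f$ over points within distance $a$ of $(\alpha_t,w_t)$. Then $\|I-\eta H\|_{\rm op}$ is at most $1+Ca\eta$, $1+2\eta$ and $1-\eta$ in Phases I, II and III, respectively. In particular, products of such matrices over time intervals have norm $\prec1$.*

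*(c) In a box, $\|\partial w_t/\partial\alpha_r\|\le C\eta\|J_{t,r+1}\|_{\rm op}$ for $r<t$.*

*Proof.* By (S.1), $\|w_{t+1}\|=(1-\eta m_t)\|w_t\|+O(\eta\epsilon)$. The map $\rho\mapsto\rho-\eta\rho(3\rho^2-1)$ is increasing on $[0,1.1]$ and decreases the endpoint by more than $2\eta$. This proves the first claim.

For the second, $e_t=\|w_t\|-3^{-1/2}$ satisfies

$$
e_{t+1}=\big\{1-3\eta\|w_t\|(\|w_t\|+3^{-1/2})\big\}e_t+O(\eta a^2).
$$

The factor in braces lies in $[0,1-\eta]$ while $\|w_t\|\ge0.55$. Induction gives (S.3).

For (b), (S.1) gives $(m_t-Ca)I\preceq H\preceq40I$. We have $m_t\ge-1$ always, and $m_t\ge1.4$ in Phase III. Part (c) follows by differentiating (2). ∎

### S.3.3 The signal coordinate

**Lemma 3.** *With probability at least $1-C/p$, GD on $\tilde f$ has the following properties for some sign and some $t_1\le2L/\eta+1$. The input $\pm(\alpha_t)$ is admissible, and*

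$$
\|\beta_t\mp e_1\|\le(1-\eta)^{t-t_1-t_2}/50\qquad(t\ge t_1+t_2). \tag{S.4}
$$

*Proof.* Work on $\mathcal E$ and (S.2). Compare GD on $\tilde f$ with a driven trajectory $(\alpha',w')$ having the same $w_0$. Suppose $\alpha'$ obeys the first coordinate of the GD equation up to an error $\eta e_t$.

Write $\Delta_t=\alpha_t-\alpha_t'$ and $v_t=\|w_t-w_t'\|$. While both inputs are bounded by $a$ and $v_t\le2a$, averaging the Hessian between the two points gives

$$
\begin{aligned}
|\Delta_{t+1}-(1+2\eta-\eta m_t')\Delta_t|&\le C\eta a(|\Delta_t|+v_t)+\eta|e_t|,\\
v_{t+1}&\le(1-\eta m_t')v_t+C\eta a(|\Delta_t|+v_t).
\end{aligned} \tag{S.5}
$$

Consequently, if $v_t\le|\Delta_t|$ and $|e_t|\le a|\Delta_t|$, then

$$
v_{t+1}\le|\Delta_{t+1}|,\qquad \Delta_{t+1}/\Delta_t=1+\eta(2-m_t'+O(a)). \tag{S.6}
$$

*Escape.* Apply (S.6) to two GD runs that differ only in $\alpha_0$. By (S.3), $|\Delta_t|\ge c(1+\eta)^t|\Delta_0|$ while both first coordinates remain in $[-a,a]$. The values of $\alpha_0$ for which a run stays there through time $\lceil2L/\eta\rceil$ thus form a set of diameter $O(p^{-3/2})$.

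The variable $\alpha_0$ is independent of the data and $w_0$, with density at most $\sqrt p$. So this set has probability $O(1/p)$. Let $t_1+1$ be the first time at which $|\alpha_t|>a$.

*Shape of the input.* Now take $\alpha'\equiv0$, for which

$$
e_t=\frac1n\sum_i b_i\,g_{b_i}(u_i^\top w_t').
$$

The trajectory $w'$ does not depend on the signs of the $b_i$. Hoeffding's inequality in these signs shows that, outside an event of probability $O(1/p)$, we have $\max_{t\le T}|e_t|\le p^{-1/3}$. Also $|\alpha_0|\le p^{-1/3}$ w.o.p.

Set $\theta_t=p^{-0.3}(1+\eta\sqrt a)^t$, which is at most $p^{-1/4}$ for $t\le T$. Let $t_0$ be the first time at which $|\alpha_t|>\theta_t$. Induction in (S.5) gives $v_t\le\theta_t$ for $t\le t_0$.

The same inequalities give $|\alpha_t|+v_t\le C^{t+1}p^{-1/3}$ for $t\le t_0$. Hence $t_0\to\infty$, and $m_t'\le1/2$ from time $t_0$ on. Thus (S.6) applies from $t_0$ through $t_1$, with $\alpha_{t+1}/\alpha_t\in[1+\eta,1+3\eta]$. This proves the Phase I conditions.

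*Convergence.* Take the sign to be positive. At time $t_1+1$ we have $\alpha\in[a,2a]$ and $\|w\|\in[0.55,1.1]$. From such a point, GD on $F$ keeps $\|\beta\|\in[0.5,1.15]$ and multiplies $\|w\|/\alpha$ by at most $1-\eta$ per step. Moreover,

$$
\alpha_{t+1}-1=\{1-3\eta\alpha_t(\alpha_t+1)\}(\alpha_t-1)-3\eta\alpha_t\|w_t\|^2.
$$

It therefore converges to $e_1$, uniformly over these starting points. Choose $t_2$ so that it is within $1/100$ of $e_1$ after $t_2-1$ steps.

For $\epsilon$ small, GD on $\tilde f$ stays within $1/100$ of this population path during those steps. Finally, $\nabla\tilde f(e_1)=0$, and $I\preceq\nabla^2\tilde f\preceq7I$ within distance $1/50$ of $e_1$. This gives (S.4) and the conditions in Phases II and III. ∎

### S.3.4 Uniform control of leave-one-out predictions

In Lemmas 4–7 and Proposition 8, we condition on $w_0$ and a regular $(b_i)$.

**Lemma 4.** *With probability at least $1-p^{-2}$, we have $|\zeta_{i,t}|\le C'\sqrt T$ simultaneously for all $i$, all $t\le T$, and all inputs in all boxes.*

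*Proof.* Fix $i,t,t_1$. Condition on the other rows, and assume the Hessian bound in $\mathcal E$ for the sample without $i$.

Let $\ell_r$ be the side lengths of the box. By Lemma 2(b), the sum $\sum_{r<t}\eta\ell_r\sup\|J^{-i}_{t,r+1}\|_{\rm op}$ is at most $C'$. Indeed, it consists of geometric series, a bounded number of Phase II terms, and a term $O_\prec(p^{-1/4})$.

After rescaling the box to a unit cube, Lemma 2(c) shows that $\alpha\mapsto w_t^{-i}$ is $C'$-Lipschitz in the maximum norm. Dudley's inequality gives $\mathbb E\sup_\alpha|u_i^\top w_t^{-i}|\le C'\sqrt T$.

Each variance is at most $1.21$. Gaussian concentration bounds the excess over this mean by $5\sqrt L$, except with probability $p^{-10}$. A union bound and (S.2) finish the proof. ∎

## S.4 Leave-one-out equations

Fix an input in a box and define the deterministic arrays

$$
R(t,s)=\mathbb E[\operatorname{tr}J_{t,s}/d\mid\mathcal E],\qquad V(t,s)=\mathbb E[w_t^\top w_s\mid\mathcal E].
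$$

Set $R(t,s)=0$ for $t<s$. Also put $q_i(t,s)=u_i^\top J_{t,s}u_i/d$.

### S.4.1 The recursion for one sample

**Lemma 5.** *W.o.p., for all $i$ and $s\le t\le T$, the quantities $\zeta_{i,t}$, $z_{i,t}$ and $q_i(t,s)$ are $\prec1$, and*

$$
\begin{aligned}
(w_t^{-i})^\top w_s^{-i}&=V(t,s)+O_\prec(p^{-1/2}),\\
z_{i,t}&=\zeta_{i,t}-\eta\kappa\sum_{r<t}R(t,r+1)g_{i,r}+O_\prec(p^{-1/2}),\\
q_i(t,s)&=R(t,s)-\eta\kappa\sum_{r=s}^{t-1}R(t,r+1)h_{i,r}q_i(r,s)+O_\prec(p^{-1/2}).
\end{aligned} \tag{S.7}
$$

*Proof.* The functions $g_{b_i}$ and $g_{b_i}'$ have Lipschitz constants $\prec1$.

*Concentration.* Take $U,U'\in\mathcal E$ with $\|U-U'\|_F\le p^a$. At a common point of norm at most $2$, their gradients differ by $O_\prec(p^{-1/2})$. Lemma 2(b) and induction give $\|w_t-w_t'\|\prec p^{-1/2}$.

The prediction vectors therefore differ by $O_\prec(1)$ in Euclidean norm, and $\|H_t-H_t'\|_F\prec1$. Telescoping gives $\operatorname{tr}(J_{t,s}-J'_{t,s})/d\prec p^{-1/2}$.

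The Gaussian $T_2$-inequality (Talagrand, 1996) implies that, for any set $A$ of probability at least $1/3$ and any $r\ge2$,

$$
\mathbb P\{\operatorname{dist}(U,A)>r\}\le\exp\{-(r-2)^2/2\}.
$$

Apply this to the parts of $\mathcal E$ above and below the median of each statistic. W.o.p., $\operatorname{tr}J_{t,s}/d$ and $w_t^\top w_s$ are within $O_\prec(p^{-1/2})$ of their medians. Since they are $\prec1$ on $\mathcal E$, the same holds with $R$ and $V$ in place of the medians.

*Deletion.* Conditionally on the other rows, Gaussian tails and the Hanson–Wright inequality give, w.o.p.,

$$
\zeta_{i,t}\prec1,\qquad u_i^\top J^{-i}_{t,s}u_j\prec p^{1/2}\ \ (j\ne i),\qquad u_i^\top J^{-i}_{t,s}u_i-\operatorname{tr}J^{-i}_{t,s}\prec p^{1/2}. \tag{S.8}
$$

Let $\Delta_t=w_t-w_t^{-i}$. With $\bar H_t$ the full-sample $ww$-block averaged between the two iterates,

$$
\Delta_{t+1}=(I-\eta\bar H_t)\Delta_t-\frac\eta n u_i\,g_{b_i}(\zeta_{i,t}).
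$$

Lemma 2(b) and induction give $\|\Delta_t\|\prec p^{-1/2}$. This proves the first line of (S.7). It also gives $z_{i,t}\prec1$ and $\|U\Delta_t\|\prec1$. The bound on $q_i$ is immediate from Lemma 2(b).

Next,

$$
H_r-H_r^{-i}=\frac1nh_{i,r}u_iu_i^\top+\frac1n\sum_{j\ne i}(h_{j,r}-h_{j,r}^{-i})u_ju_j^\top,\qquad \sum_{j\ne i}(h_{j,r}-h_{j,r}^{-i})^2\prec1. \tag{S.9}
$$

This matrix has Frobenius norm $\prec1$. Use the identity

$$
J_{t,s}=J^{-i}_{t,s}-\eta\sum_{r=s}^{t-1}J^{-i}_{t,r+1}(H_r-H_r^{-i})J_{r,s}. \tag{S.10}
$$

Together with (S.8), it yields $u_i^\top J^{-i}_{t,s}u_i/d=R(t,s)+O_\prec(p^{-1/2})$.

*The two recursions.* Taylor expansion around the leave-one-out trajectory gives

$$
\Delta_{r+1}=(I-\eta H_r^{-i})\Delta_r-\frac\eta nu_ig_{i,r}-\frac\eta n\sum_{j\ne i}u_je_{j,r},\qquad \sum_{j\ne i}|e_{j,r}|\le3\tau\|U\Delta_r\|^2\prec1.
$$

Solve this recursion and multiply by $u_i^\top$. By (S.8), the remainders contribute $O_\prec(p^{-1/2})$. This proves the second line of (S.7).

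Finally, take the quadratic form of (S.10) in $u_i$. The rank-one part of (S.9) gives the sum in the third line. By (S.8) and Cauchy–Schwarz, each remaining term is

$$
\prec\frac{p^{1/2}}{nd}\,\|UJ_{r,s}u_i\|\prec p^{-1/2}. \qquad ∎
$$

### S.4.2 Closing the equations

Define $\Gamma(t,r)$, for $r\le t<T$, by the triangular system

$$
R(t+1,s)=R(t,s)-\eta\sum_{r=s}^t\Gamma(t,r)R(r,s)\qquad(s\le t). \tag{S.11}
$$

For a sequence $h$, let $R_h$ solve (S.11) with $\Gamma(t,t)$ replaced by $\Gamma(t,t)+\kappa h_t$ and with $R_h(s,s)=1$.

Given $b$ and a sequence $\zeta$, define the scalar process $\delta_0=0$ and

$$
\delta_{t+1}=\delta_t-\eta\sum_{r\le t}\Gamma(t,r)\delta_r-\eta\kappa\,g_b(\zeta_t+\delta_t). \tag{S.12}
$$

Put $G_t=g_b(\zeta_t+\delta_t)$ and $h_t=g_b'(\zeta_t+\delta_t)$. Variation of constants gives $\delta_t=-\eta\kappa\sum_{r<t}R(t,r+1)G_r$. Writing $\partial_r=\partial/\partial\zeta_r$, it also gives

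$$
\partial_tG_t=h_t,\qquad \partial_rG_t=-\eta\kappa\,h_tR_h(t,r+1)h_r\quad(r<t). \tag{S.13}
$$

Let $\langle\cdot\rangle$ denote expectation when $b$ is uniform on $b_1,\dots,b_n$, $\omega\sim N(0,V)$ is independent of $b$, and $\zeta_t=\alpha_tb+\omega_t$. Define

$$
Q(t,s)=\langle G_tG_s\rangle,\qquad \mu_t=3\alpha_t^2+3V(t,t)-1.
$$

The bounds on $m_t$ in Lemma 2 also hold for $\mu_t$. Let $(S_t)$ be the condition

$$
|\Gamma(r,r)-\mu_r|+\sum_{r'<r}|\Gamma(r,r')|\le a\qquad\text{for all }r<t.
$$

Below, $\mathcal O$ denotes a term that is $O_\prec(p^{-1/4})$.

**Lemma 6.** *Assume $(S_t)$. Then:*

*(a) W.o.p., $z_{i,s}=\zeta_{i,s}+\delta_s(\zeta_i,b_i)+\mathcal O$ for all $i$ and $s\le t$.*

*(b) If $t<T$, then $\Gamma(t,r)=\langle\partial_rG_t\rangle+\mathcal O$ for $r\le t$.*

*(c) For $s,s'\le t$,*

$$
V(s,s')=\|w_0\|^2R(s,0)R(s',0)+\eta^2\kappa\sum_{r<s,\ r'<s'}R(s,r+1)Q(r,r')R(s',r'+1)+\mathcal O. \tag{S.14}
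$$

*(d) If $t<T$, then $V(t+1,t+1)\ge V(t,t)-2\eta\langle G_t(\omega_t+\delta_t)\rangle+\mathcal O$.*

*Proof.* Consider any sequence $h$ with entries in $[-8L,3\tau^2]$. Under $(S_t)$, the absolute coefficients in the recursion for $R_h$ sum to at most $1+Ca\eta$, except in Phase II, where the sum is at most $1+C\eta$. Hence $R_h\prec1$ through time $t$.

By variation of constants, $R_h$ is Lipschitz in $h$. Likewise $\delta_s$, $G_s$ and $h_s$ are Lipschitz in $\zeta$. All these Lipschitz constants are $\prec1$.

The second line of (S.7) says that $z_i$ is exactly $\zeta+\delta$ for a sequence $\zeta=\zeta_i+O_\prec(p^{-1/2})$. This proves (a). Solving the third line similarly gives $q_i(t,s)=R_h(t,s)+\mathcal O$, with $h$ evaluated at $(\zeta_i,b_i)$.

Given the other rows, $\omega_i$ is centered Gaussian. Its covariance $V^{-i}$ is w.o.p. within $O_\prec(p^{-1/2})$ of $V$ in trace norm. The Powers–Størmer inequality $\|A^{1/2}-B^{1/2}\|_F^2\le\|A-B\|_{\rm tr}$ therefore couples $\omega_i$ to $\omega$ with $L^2$ error $\mathcal O$.

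It follows that expected sample averages of the functions below equal their $\langle\cdot\rangle$ averages up to $\mathcal O$. Exceptional events are negligible, since all quantities are polynomially bounded on $\mathcal E$.

Take expectations in the exact identity

$$
\frac{\operatorname{tr}J_{t+1,s}}d=\frac{\operatorname{tr}J_{t,s}}d-\frac\eta n\sum_i h_{i,t}q_i(t,s).
$$

Variation of constants also gives $R_h(t,s)=R(t,s)-\eta\kappa\sum_{r=s}^{t-1}R_h(t,r+1)h_rR(r,s)$. By (S.11) and (S.13),

$$
\sum_r\Gamma(t,r)R(r,s)=\langle h_tR_h(t,s)\rangle+\mathcal O=\sum_r\langle\partial_rG_t\rangle R(r,s)+\mathcal O.
$$

The inverse of the matrix $(R(r,s))_{r,s\le t}$ can be read from (S.11), and it has bounded entries by $(S_t)$. This proves (b).

Next, take the inner product of (2) with $w_s$. For $r<t$ and $s\le t$,

$$
V(r+1,s)=V(r,s)-\eta\langle G_r(\omega_s+\delta_s)\rangle+\mathcal O.
$$

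Gaussian integration by parts and (b) turn this into

$$
V(r+1,s)=V(r,s)-\eta\sum_{r'\le r}\Gamma(r,r')V(r',s)+\eta^2\kappa\sum_{r'<s}Q(r,r')R(s,r'+1)+\mathcal O.
$$

Solving first for $s=0$, and then for general $s$, proves (c). For (d), expand $\|w_{t+1}\|^2$ and drop the nonnegative term of order $\eta^2$. ∎

### S.4.3 Moment bounds

Iterating (S.11) writes $R(t,s)$ as a sum over increasing paths from $s$ to $t$. A step from $r$ to $r+1$ has weight $1-\eta\Gamma(r,r)$. A step from $r'<r$ to $r+1$ has weight $-\eta\Gamma(r,r')$.

Let $\hat R$ be the same sum with absolute weights, and put

$$
k_t=\max_{s\le t}\ \eta\kappa\sum_{r<s}\hat R(s,r+1).
$$

We use $L^q$ norms under $\langle\cdot\rangle$ for finitely many fixed values of $q$.

**Lemma 7.** *Assume $(S_t)$, $t<T$ and $k_t\le1$. For $r\le s\le t$,*

$$
\begin{gathered}
\|\delta_s\|_q+\|h_s-(3\zeta_s^2-b^2)\|_q+\|G_s-\zeta_s(\zeta_s^2-b^2)\|_q\le C(k_t+\sigma),\\
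\|R_h(s,r)-R(s,r)\|_q\le C\sigma^2\hat R(s,r).
\end{gathered}
$$

*These bounds remain valid with $\zeta=\lambda\alpha b+\omega$, for $\lambda\in[0,1]$. Moreover,*

$$
|\Gamma(t,t)-\mu_t|+\sum_{r<t}|\Gamma(t,r)|\le C(k_t+\sigma).
$$

*Proof.* Passing from $R$ to $R_h$ multiplies the weight of each unit step by

$$
1-\frac{\eta\kappa h_r}{1-\eta\Gamma(r,r)}\in[0,\,1+2\kappa b^2],
$$

whenever $-b^2\le h_r\le3\tau^2$. A path uses each step at most once. With $\Xi=e^{2\sigma^2b^2}$, we obtain

$$
|R_h(s,r)|\le\Xi\hat R(s,r),\qquad |R_h(s,r)-R(s,r)|\le2\kappa\Xi\hat R(s,r)\sum_{r'<s}|h_{r'}|.
$$

The required moments of $\Xi$ are bounded, by (S.2).

Write $g_b(\zeta_r+\delta_r)=g_b(\zeta_r)+\bar h_r\delta_r$, with $\bar h_r\in[-b^2,3\tau^2]$. Then (S.12) gives

$$
\delta_s=-\eta\kappa\sum_{r<s}R_{\bar h}(s,r+1)\,g_b(\zeta_r).
$$

Since $|g_b(\zeta)|\le|\zeta|^3+b^2|\zeta|$, we get $\|\delta_s\|_q\le Ck_t$.

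The other norm bounds follow from Hölder's inequality. The effect of truncating $\zeta_s$ is negligible, because $\tau^2\ge\nu C_0L$. Only bounded Gaussian variances and $|\alpha_s|\le1.2$ were used, so $\alpha$ may be replaced by $\lambda\alpha$. The last claim follows from Lemma 6(b), (S.13) and $T\mathcal O=o(\sigma)$. ∎

## S.5 Positivity and the memory bound

**Proposition 8.** *For every admissible input, $(S_T)$ holds. For $t\le t_1$, we also have $R(t,\cdot)\ge0$ and*

$$
k_t\le2\sigma,\qquad \Gamma(t,t)\ge-C\sigma,\qquad \sum_{r<t}|\Gamma(t,r)|\le C\sigma.
$$

*Proof.* In Phase I we use induction on $t\le t_1$. The hypothesis is $(S_t)$ together with

$$
\Gamma(r,r')\le0,\qquad Q(r,r')\ge0\quad(r'<r<t),\qquad\qquad Q(r,r)\ge1/2\quad(r<t).
$$

These are exact inequalities, so the errors $\mathcal O$ do not accumulate along the induction.

*Step 1: Consequences of positivity.* All path weights through time $t$ are nonnegative, so $R=\hat R$. Keeping only paths through $r$ gives

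$$
R(s,r')\ge R(s,r)R(r,r')\qquad(r'\le r\le s\le t).
$$

Keeping only the path of unit steps, and using (S.3), gives $R(s,r)\ge p^{-Ca}$.

Every main term in (S.14) is nonnegative, and the first is at least $p^{-Ca}$. For small $a$, the error in (S.14) is therefore a relative error $o(1)$. It follows that, for $r\le s\le t$ and $s'\le t$,

$$
V(s,s')\ge p^{-Ca},\qquad R(s,r)V(r,s')\le2V(s,s').
$$

Keeping only the diagonal of $Q$ in (S.14), and using $V(s,s)\le1.21$, gives

$$
\eta^2\kappa\sum_{r<s}R(s,r+1)^2\le3.
$$

Cauchy–Schwarz now yields $k_t\le2\sigma$. Lemma 7 gives $(S_{t+1})$ and the asserted bound on $\sum_{r<t}|\Gamma(t,r)|$.

*Step 2: Two moment inequalities.* Let $(\xi,\xi')$ be centered and jointly Gaussian, independent of $b$, with variances $v,v'\in[1/3-Ca^2,1.21]$. By (S.2),

$$
\begin{aligned}
\langle(3\xi^2-b^2)(3\xi'^2-b^2)\rangle&=2+(3v-1)(3v'-1)+18\operatorname{Cov}(\xi,\xi')^2+o(1)\ge1.9,\\
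\langle b^2(3v-b^2)(3v'-b^2)\rangle&=6+9(v-1)(v'-1)+o(1)\ge4.
\end{aligned} \tag{S.15}
$$

In Phase I, Lemma 7 shows that $h_s=3\omega_s^2-b^2+O(a)$ in $L^q$.

*Step 3: The sign of $\Gamma$.* For $r<t$, Lemmas 6 and 7 give

$$
\Gamma(t,r)=-\eta\kappa R(t,r+1)\{\langle h_th_r\rangle+O(\sigma^2)\}+\mathcal O.
$$

The expression in braces is at least $1$, by (S.15). Since $\eta\kappa R(t,r+1)\ge p^{-Ca}$, we conclude that $\Gamma(t,r)<0$.

*Step 4: The sign of $Q$.* Fix $s\le t$, and split $Q(t,s)$ into a conditional covariance and a product of conditional means, given $b$.

Let $\omega^\lambda=\lambda\omega+\sqrt{1-\lambda^2}\,\omega'$, where $\omega'$ is an independent copy of $\omega$. The Gaussian covariance identity gives

$$
\langle\operatorname{Cov}(G_t,G_s\mid b)\rangle=\sum_{r\le t,\ r'\le s}V(r,r')\int_0^1\big\langle\partial_rG_t(\alpha b+\omega)\,\partial_{r'}G_s(\alpha b+\omega^\lambda)\big\rangle\,d\lambda.
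$$

By (S.15), the term $(r,r')=(t,s)$ is at least $V(t,s)$. For $r<t$, Lemma 7 gives

$$
\|\partial_rG_t\|_q\le C\eta\kappa R(t,r+1)\le C\kappa R(t,r),
$$

and the same holds with $s$ in place of $t$. By Step 1, the other terms total at most $C\kappa TV(t,s)=C\sigma^2V(t,s)$ in absolute value. The covariance part is therefore at least $V(t,s)/2$.

Since $G_t$ is odd in $\zeta$, its conditional mean is

$$
\mathbb E[G_t\mid b]=b\sum_{r\le t}\alpha_r\int_0^1\mathbb E[\partial_rG_t(\lambda\alpha b+\omega)\mid b]\,d\lambda.
$$

In the coefficients of this sum, replace $\alpha_r$ by $\alpha_r^+=\alpha_r\mathbf 1_{\{r\ge t_0\}}$, at a cost $\mathcal O$ in $L^q$. The sequence $\alpha^+$ is nonnegative and nondecreasing. Hence the terms $r<t$ have total $L^q$ norm at most $Ck_t\alpha_t^+$, and

$$
\mathbb E[G_t\mid b]=\alpha_t^+\big\{b(3V(t,t)-b^2)+O(a)\big\}+\mathcal O\quad\text{in }L^q.
$$

By the second inequality in (S.15), the product of conditional means has average at least $\alpha_t^+\alpha_s^++\mathcal O$. Thus $Q(t,s)\ge V(t,s)/2+\mathcal O>0$.

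Finally, with $v=V(t,t)\ge0.3$,

$$
Q(t,t)=15v^3-6v^2+3v+O(a)\ge1/2.
$$

This closes the induction.

*Step 5: The diagonal.* Lemma 7 and Gaussian integration by parts give $\langle G_t(\omega_t+\delta_t)\rangle=V(t,t)\mu_t+O(\sigma)$. For $t<t_1$, admissibility gives $\alpha_{t+1}^2\ge\alpha_t^2-p^{-1/2}$. Lemma 6(d) then implies

$$
\mu_{t+1}\ge\{1-6\eta V(t,t)\}\mu_t-C\eta\sigma.
$$

Since $\mu_0>0$ and $V(t,t)\ge0.3$, we get $\mu_t\ge-C\sigma$ throughout Phase I. By Lemma 7, $\Gamma(t,t)\ge-C\sigma$.

*Step 6: Phases II and III.* Let $k_t^+=\max(k_t,2\sigma)$. Under $(S_{t+1})$, the recursion for $\hat R$ gives

$$
\eta\kappa\sum_{r\le t}\hat R(t+1,r+1)\le(1-\eta\mu_t+\eta a)k_t^++\eta\kappa.
$$

Thus $k^+$ grows by a factor at most $1+3\eta$ per step for $t_1\le t\le t_1+t_2$. It does not grow afterwards, since $\mu_t\ge1.4$.

So $k_t\le C'\sigma$ as long as the conditions $(S_t)$ hold. For $\sigma$ small, Lemma 7 then gives $(S_{t+1})$. Induction proves $(S_T)$. ∎

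## S.6 Proof of Theorem 2

Condition on $w_0$ and a regular $(b_i)$. There are at most $e^{C'L^2}$ admissible inputs with entries in $p^{-3}\mathbb Z$. By Proposition 8 and a union bound, Lemma 6(a) holds w.o.p. for all of them through time $T$.

Also assume the event of Lemma 4, so that $|\zeta_{i,t}|,|b_i|\le M=C'\sqrt T$. We now bound the scalar process (S.12) for these inputs and samples.

Let $D=A\sqrt{\sigma/\kappa}=A\sqrt{T/\sigma}$, where $A$ is a large absolute constant. For small $\sigma$, we have $4M\le D\le\tau/2$. The map

$$
\delta\mapsto(1-\eta\Gamma(t,t))\delta-\eta\kappa\,g_b(\zeta_t+\delta)
$$

is increasing, and $g_b(\zeta_t+D)\ge3D^3/8$. If $t\le t_1$ and $\max_{r\le t}|\delta_r|\le D$, Proposition 8 gives

$$
\delta_{t+1}\le D+C\eta\sigma D-\tfrac38\eta\kappa D^3=D+\eta\sigma D\big(C-\tfrac38A^2\big)\le D.
$$

The lower bound $\delta_{t+1}\ge-D$ is symmetric.

For later times, apply the same argument at any level $D'\ge D$, using only $g_b(\zeta_t+D')\ge0$ and $(S_T)$. The bound grows by a factor at most $1+3\eta$ per step in Phase II, and does not grow in Phase III. Therefore

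$$
\max_{i,\ t\le T}|z_{i,t}|\le C'\sqrt{\sigma/\kappa}\le\tau/2, \tag{S.16}
$$

once $\sigma$ is small relative to $\nu$. The same argument covers negatives of admissible inputs, after replacing $(b_i)$ by $(-b_i)$.

Now consider GD on $\tilde f$, on the event of Lemma 3. Round its first coordinates toward zero to the grid $p^{-3}\mathbb Z$. This preserves admissibility, since (S.4) leaves a margin in Phase III. By Lemma 2(b,c), the rounding changes each prediction by at most $p^{-2}$. Thus (S.16) shows that every prediction is below $\tau$ through time $T$.

For $t\ge T$, (S.4) gives $\|\beta_t\mp e_1\|\le1/p$. Hence $|x_i^\top\beta_t|\le\sqrt{8L}+1\le\tau$ at those times too.

The truncation is therefore never active, and GD on $\tilde f$ coincides with (1). Since $t_1+t_2\le3L/\eta$ for large $p$, (S.4) is the claimed bound. The excluded events have total probability $O(1/p)$, and enlarging $C_0$ covers small $p$. ∎
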